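# THE ASYMMETRIC SIMPLE EXCLUSION PROCESS IN THE PLANE: FLUCTUATIONS BEFORE AND AFTER SHOCKS

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider the simple exclusion process on $\mathbb Z^2$ with a fixed drift along the first axis and symmetric jumps along the second, started from a product measure with a piecewise smooth profile. We prove the non-equilibrium central limit theorem for the density field on the Euler scale. The limit is the initial white noise carried by the characteristics of the Burgers equation, and each shock collects the noise of the characteristics it has absorbed. The shocks may be curved, form spontaneously and merge. Near the singularities of the solution the test functions must be constant in the direction of the drift; elsewhere they are arbitrary. A second central limit theorem, in windows of $\sqrt N$ rows, detects the noise of the dynamics and gives Gaussian displacements of order $N^{1/4}$ for the shocks. In every dimension $d\ge2$ we show that the hydrodynamic limit holds for these test functions with error $N^{-1+\varepsilon}$.

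## §1. Introduction and results.

On the Euler scale, the density of an asymmetric exclusion process follows the entropy solution of a conservation law (Rezakhanlou (1991)). Write the sites of $\mathbb Z^d$, $d\ge2$, as $z=(x,y)$ with $x\in\mathbb Z$ and $y\in\mathbb Z^{d-1}$. Let $e=(1,0)$, fix $p>q\ge0$, and set
$$
LF(\eta)=\sum_z\big[p\,\eta(z)(1-\eta(z+e))+q\,\eta(z+e)(1-\eta(z))\big]\big(F(\eta^{z,z+e})-F(\eta)\big)+\sum_{\{z,z'\}}\big(F(\eta^{z,z'})-F(\eta)\big).
$$
The last sum runs over the *transversal* bonds, those orthogonal to $e$, and $\eta^{z,z'}$ is $\eta$ with the two values exchanged. Let $\eta_t$ have generator $NL$ and start from the product measure with densities $\rho_0(z/N)$. The conservation law is
$$
\partial_t\rho+\partial_xf(\rho)=0,\qquad f(\rho)=\gamma\chi(\rho),\quad \chi(\rho)=\rho(1-\rho),\quad\gamma=p-q.\tag{1.1}
$$

We study the central limit theorem attached to this law of large numbers. In one dimension, Ferrari and Fontes (1994) proved that the fluctuation of a shock can be read from the initial configuration, in the interval whose characteristics have entered the shock. Ferrari, Fontes and Vares (2000), cited below as [FFV], extended this to shocks that meet. Rezakhanlou (2002) treated general profiles in the totally asymmetric case, and Seppäläinen (2002) did so for Hammersley's process. These proofs use the order of the particles on the line or a variational formula, and neither is available when $d\ge2$.

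In higher dimensions, equilibrium fluctuations were obtained for $d\ge3$ by Chang, Landim and Olla (2001). The superdiffusive behavior in $d=2$ is the subject of Moulard (2026). Out of equilibrium there are central limit theorems on the diffusive scale for $d\le3$, by Jara and Menezes (2018) and Landim and Sethuraman (2026). Alexander, Cheng, Janowsky and Lebowitz (1992) simulated a straight shock of the present model in $d=2$ and found the fluctuation exponent $1/4$. We know of no published non-equilibrium central limit theorem on the Euler scale for an exclusion process with fixed drift in $d\ge2$, even for smooth solutions of (1.1). Our goal is such a theorem in $d=2$, valid also after shocks appear.

Assume that $\rho_0$ takes values in a compact subset of $(0,1)$ and is piecewise smooth. By this we mean that there are finitely many smooth functions $c_1(y)<\dots<c_n(y)$, possibly none, such that $\rho_0$ extends smoothly to the closure of each region delimited by their graphs.

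**Definition of $R_t$.** By the Hopf–Lax formula, the backward characteristics from $(x,y)$ at time $t$ end at the maximizers of
$$
a\mapsto\int_0^a\rho_0(a',y)\,da'-\frac{(\gamma t-x+a)^2}{4\gamma t}.
$$
Call $(x,y)$ *regular* if the maximizer $a$ is unique, $(a,y)$ is not on one of the graphs, and $2\gamma t\,\partial_x\rho_0(a,y)<1$. Then $\rho$ is smooth near the characteristic $x_s=a+sf'(\rho_0(a,y))$, $0\le s\le t$. The set $R_t$ of regular points is open. For smooth $\rho_0$ it is the whole space until the first shock, and it has full measure at all times by Sard's theorem.

**Definition of $\varphi_s$.** Call $\varphi\in C_c^\infty(\mathbb R^d)$ *admissible* at time $t$ if $\partial_x\varphi$ is supported in $R_t$. For $0\le s\le t$ put
$$
\varphi_s(x,y)=\int\partial_x\varphi(x',y)\,\mathbf 1\{x'_s<x\}\,dx',
$$
where $x'_s$ is the characteristic ending at $(x',y)$ at time $t$. Then $\varphi_t=\varphi$, and $\varphi_s$ is smooth with compact support. Its derivative $\partial_x\varphi_s$ vanishes off these characteristics, and
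$$
\partial_s\varphi_s+f'(\rho)\,\partial_x\varphi_s=0.\tag{1.2}
$$
Thus $\varphi_0(a,y)$ is the value of $\varphi$ at the point reached by following the characteristic from $(a,y)$, and then the shock that absorbs it, if there is one.

In $d=2$ the fluctuation field is
$$
Y^N_t(\varphi)=\frac1N\sum_z\varphi(z/N)\big(\eta_t(z)-E\eta_t(z)\big).
$$

**Theorem 1.1.** *Let $d=2$ and let $\varphi$ be admissible at time $t$. For every $\varepsilon>0$,*
$$
E\big(Y_t^N(\varphi)-Y_0^N(\varphi_0)\big)^2\le C_\varepsilon N^{-1/2+\varepsilon}.
$$
*Consequently, finitely many variables $Y^N_t(\varphi)$, possibly at different times, converge jointly to a centered Gaussian vector with covariances $\iint\varphi_0\,\tilde\varphi_0\,\chi(\rho_0)\,dx\,dy$.*

A test function that is constant across a shock measures the mass carried by it. In the limit this mass is the initial noise of the region the shock has absorbed. Distinct shocks are therefore independent. When shocks have merged their masses add, so the displacement of the resulting shock is the average of theirs, weighted by their jumps. This is the rule found in [FFV] on the line.

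The randomness of the dynamics does not appear in Theorem 1.1. It does appear in a window of $\sqrt N$ rows, where one can also center by the solution of (1.1). Let $\psi_\lambda=\exp(\lambda\,d^2/dy^2)\psi$.

**Theorem 1.2.** *Let $d=2$, $y_0\in\mathbb R$ and $\varphi,\psi\in C_c^\infty(\mathbb R)$, with $\operatorname{supp}\varphi'\times\{y_0\}\subset R_t$. Define $\varphi_s(x)$ as above in the row $y_0$. Then*
$$
N^{-3/4}\sum_{x,y}\varphi\Big(\frac xN\Big)\,\psi\Big(\frac{y-Ny_0}{\sqrt N}\Big)\Big(\eta_t(x,y)-\rho\Big(\frac xN,\frac yN,t\Big)\Big)
$$
*converges in law to a centered Gaussian variable with variance*
$$
\|\psi_t\|_2^2\int\varphi_0^2\,\chi(\rho_0(x,y_0))\,dx+2\int_0^t\|\psi'_{t-s}\|_2^2\int\varphi_s^2\,\chi(\rho(x,y_0,s))\,dx\,ds.\tag{1.3}
$$

Consider an isolated shock with jump $m$, and measure its displacement by the mass around it divided by $-m$. By Theorem 1.2 the displacement, averaged over the window, is Gaussian of order $N^{1/4}$. Let $\mu(s)$ be the integral of $\chi(\rho(\cdot,y_0,s))$ between the two characteristics that enter the shock at time $t$. If $\varphi$ shrinks to the shock and $\psi$ to a point mass, (1.3) divided by $m^2$ tends to
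$$
\frac1{m^2\sqrt{8\pi}}\Big(\frac{\mu(0)}{\sqrt t}+\frac12\int_0^t\frac{\mu(s)}{(t-s)^{3/2}}\,ds\Big).
$$

We say that an event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$.

**Theorem 1.3.** *Let $d\ge2$, $\varepsilon>0$, and let $\varphi$ be admissible at time $t$. Then w.o.p.*
$$
\Big|N^{-d}\sum_z\varphi(z/N)\,\eta_t(z)-\int\varphi\,\rho(\cdot,t)\Big|\le N^{-1+\varepsilon}.
$$

All three theorems follow from a bound on the quadratic part of the current, Theorem 2.1. For smooth solutions this bound comes from the relative entropy method of Yau (1991), with the replacement by flows of Jara and Menezes (2018).

After shocks appear the entropy is no longer small. We use second class particles to show that, near a regular characteristic, $\eta_t$ still coincides with a process whose profile stays smooth, except on a fraction $N^{-1+\varepsilon}$ of the sites. The comparison is organized by front tracking (Dafermos (1972)). It is related to the construction of hydrodynamic limits from Riemann problems by Bahadoran, Guiol, Ravishankar and Saada (2006), but it yields sitewise inequalities.

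Summed over the plane, the resulting error is slightly larger than the fluctuations. However, strips of about $\sqrt N$ rows are almost independent, so their errors cancel after centering.

## §2. Second class particles and entropy.

We use the graphical construction. Arrows $z\to z+e$ and $z+e\to z$ appear at rates $Np$ and $Nq$. The contents of each transversal bond are exchanged at rate $N$. A process with initial densities $w(z)$ starts from $\mathbf 1\{U_z<w(z)\}$, with $U_z$ independent and uniform on $[0,1]$. All processes share the clocks and the $U_z$, so order is preserved. The stationary process with density $u$ is denoted $\sigma^u$.

The sites where $\omega>\omega'$ form the *excess* of $\omega$ over $\omega'$; these are the second class particles. Inspection of one bond shows that they are never created. While it survives, each of them moves transversally as a simple random walk, and takes at most one step along $e$ at each arrow touching its site.

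Fix $t$, a number $\kappa\in(0,1/30)$ and a bounded sequence $y_N\in\mathbb R^{d-1}$. Let $M=\lfloor N^{1/2+\kappa}\rfloor$. Let $\mathbb T$ be the box with sides $AN,M,\dots,M$ centered at $(0,Ny_N)$, where $A$ is a large integer. Make it a torus, using new clocks for the new bonds. Poisson and random walk tails give two properties.

**Finite speed.** There is $C_0$ such that, for fixed $s$ and $\tau>0$, w.o.p. no second class particle on $\mathbb T$ moves more than $C_0\tau N$ along $e$ during $[s,s+\tau]$.

**Localization.** W.o.p. the processes on $\mathbb T$ and on $\mathbb Z^d$ agree up to time $t$ on the concentric box of half the size. Indeed, discrepancies are born only on the boundary, and their expected number is polynomial in $N$. Each would have to travel a distance of order $AN$ along $e$, or of order $M$ transversally. Processes on disjoint boxes are independent.

Put
$$
\ell=\lfloor N^{(1-2\kappa)/d}\rfloor,\qquad K_0=N^{2\kappa-1}|\mathbb T|\asymp|\mathbb T|\,\ell^{-d}\asymp|\mathbb T|\,(M/N)^2 .
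$$
Macroscopic functions are evaluated at $z/N$, and $\langle g,\omega\rangle=\sum_zg(z)\omega(z)$. Constants $C$ do not depend on $N$.

**Theorem 2.1.** *Let $\mathcal K\subset R_t$ be compact. Let $a_s(z)$ be deterministic with $|a|\le1$. Suppose it vanishes unless $|y-Ny_N|_\infty\le M/8$ and $(z/N,s)$ lies on a characteristic ending in $\mathcal K$. Then w.o.p., uniformly in $y_N$ and $a$,*
$$
\Big|\int_0^t\sum_za_s(z)\,(\eta_s-\rho)(z)\,(\eta_s-\rho)(z+e)\,ds\Big|\le N^{2\kappa}K_0,\tag{2.1}
$$
$$
\Big|\int_0^t\langle a_s,\eta_s-\rho\rangle\,ds\Big|\le N^{\kappa}|\mathbb T|\,M/N.\tag{2.2}
$$

The proof takes up this section and the next, in which all processes live on $\mathbb T$.

Let $r(x,s)$, $0\le s\le t$, be a smooth solution of (1.1) on the circle of length $A$, with values in a compact subset of $(0,1)$. It may depend on $N$, with uniform bounds. A *smooth process with profile $r$* is one whose initial densities are within $CM/N$ of $r(\cdot,0)$. Let $\nu_s$ be the product measure with densities $r(\cdot,s)$, and write $\hat\omega=\omega-r$.

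Let $\pi_k$ be the uniform distribution on $\{0,\dots,k-1\}^d$, and define the block averages
$$
g^\leftarrow(z)=\sum_w\pi_\ell(w)\,g(z-w),\qquad g^\to(z)=\sum_w\pi_\ell(w)\,g(z+e+w).
$$
For a bounded weight $a$ put
$$
\Gamma_a(\omega)=\sum_za(z)\hat\omega(z)\hat\omega(z+e),\qquad\Lambda_a(\omega)=\langle(a\hat\omega)^\leftarrow,\hat\omega^\to\rangle,\qquad S_a(\omega)=\|(a\hat\omega)^\leftarrow\|_2^2+\|\hat\omega^\to\|_2^2 .
$$

The current across $(z,z+e)$ is $j(z)=p\,\omega(z)-q\,\omega(z+e)-\gamma\,\omega(z)\omega(z+e)$. Let $\nabla G(z)=G(z+e)-G(z)$. For smooth $G$, expansion around $r$ and summation by parts give
$$
N\langle\nabla G,j\rangle=\langle\partial_xG,\,f(r)+f'(r)\hat\omega\rangle-\gamma\,\Gamma_{\partial_xG}(\omega)+\text{error},\tag{2.3}
$$
with an error $O(1/N)$ per site. The same formula holds for $j^*(z)=p\,\omega(z+e)-q\,\omega(z)-\gamma\,\omega(z)\omega(z+e)$.

Let $P_{s_1}$ be the law of the process on $[s_1,s_2]\subset[0,t]$ started from $\nu_{s_1}$, and let $H$ denote relative entropy.

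**Lemma 2.2.** *Let $Q$ have a bounded density with respect to $P_{s_1}$, with $H(Q|P_{s_1})\le K$ and $K\ge K_0$. Let $\mu_s$ be its marginals. For bounded deterministic $a_s(z)$,*
$$
H(\mu_s|\nu_s)\le CK,\qquad E_QS_a(\omega_s)\le CK,\qquad\Big|E_Q\int_{s_1}^{s_2}(\Gamma_a-\Lambda_a)(\omega_s)\,ds\Big|\le CKN^{-\kappa}\log^2N .
$$

**Proof:** Mixing $Q$ with a small multiple of $P_{s_1}$, we may assume that $F_s=d\mu_s/d\nu_s$ is positive. It is Lipschitz in $s$. Write $H_s=H(\mu_s|\nu_s)$ and
$$
\mathcal D_s=\sum_{\omega,\omega'}\nu_s(\omega)\,c(\omega,\omega')\big(\sqrt{F_s(\omega')}-\sqrt{F_s(\omega)}\big)^2,
$$
where $c$ denotes the jump rates of $L$.

*Step 1: squares.* Let $W_i$ be at most $C|\mathbb T|$ linear forms in $\hat\omega$. Suppose each is supported in a cube of side $C\ell$, with $O(1)$ forms per cube position, and has coefficients whose squares add up to at most $v$. By Hoeffding's inequality, $\nu_s[\exp(W_i^2/Cv)]\le2$. Split the forms into $C\ell^d$ classes with disjoint supports within each class, and apply the entropy inequality to each class. This gives
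$$
\mu_s\Big[\sum_iW_i^2\Big]\le Cv\,\ell^d(H_s+K_0).\tag{2.4}
$$
In particular $\mu_s[S_a]\le C(H_s+K_0)$. Note also that $|\Lambda_a|\le S_a$.

*Step 2: replacement.* There is a function $\Phi$ on the bonds $\beta=(\beta^-,\beta^+)$ of $\{0,\dots,2\ell\}^d$ such that, for all $g$,
$$
g(0)-\langle\pi_\ell*\pi_\ell,g\rangle=\sum_\beta\Phi(\beta)\big(g(\beta^-)-g(\beta^+)\big),\qquad\sum_\beta\Phi(\beta)^2\le C\log^2N .
$$
To see this, take a function with zero sum, bounded by $Ck^{-d}$, on a cube of side $2k$. Leveling it along one coordinate after another writes it as the divergence of a flow bounded by $Ck^{1-d}$, hence of bounded $\ell^2$ norm. Apply this to $\pi_1-\pi_2,\ \pi_2-\pi_4,\dots,\ \pi_{2^m}-\pi_\ell$ and $\pi_\ell-\pi_\ell*\pi_\ell$, and add the flows.

It follows that
$$
\Gamma_a-\Lambda_a=\sum_\beta W_\beta\big(\hat\omega(\beta^-)-\hat\omega(\beta^+)\big),\qquad W_\beta=\sum_za(z)\hat\omega(z)\,\Phi(\beta-z-e).
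$$
The form $W_\beta$ does not depend on the two sites of $\beta$. Exchanging them changes $\nu_s$ by a factor $1+O(1/N)$. Hence the $\mu_s$-mean of the term $\beta$ equals
$$
\tfrac12\,\nu_s\big[W_\beta\,(\omega(\beta^-)-\omega(\beta^+))\,(F_s(\omega)-F_s(\omega^\beta))\big]+O(1/N)\,\mu_s[|W_\beta|].
$$
Factor the difference of $F_s$ through its square root, and use Young's inequality and (2.4). For $0<\theta\le N$ we get
$$
\big|\mu_s[\Gamma_a-\Lambda_a]\big|\le\theta\,\mathcal D_s+C\theta^{-1}\ell^d\log^2N\,(H_s+K_0).\tag{2.5}
$$

*Step 3: entropy.* Let $g_s=\frac12\log F_s$. The exponential of
$$
g_s(\omega_s)-g_{s_1}(\omega_{s_1})-\int_{s_1}^s\big(\partial_ug_u+Ne^{-g_u}Le^{g_u}\big)(\omega_u)\,du
$$
has $P_{s_1}$-mean one. So this expression has $Q$-mean at most $K$. Computing that mean and using $H_{s_1}\le K$, we obtain
$$
H_s+N\int_{s_1}^s\mathcal D_u\,du\le3K+\int_{s_1}^s\mu_u[V_u]\,du,\qquad V_u=N\frac{\nu_uL}{\nu_u}-\partial_u\log\nu_u .
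$$
Put $\lambda=\log(r/(1-r))$. The transversal bonds do not contribute to $V$, and expanding the others gives
$$
V=-N\langle\nabla\lambda,j^*\rangle-\langle\partial_s\lambda,\hat\omega\rangle+O(|\mathbb T|/N).
$$
Now use (2.3). The linear terms cancel because $\partial_s\lambda+f'(r)\partial_x\lambda=0$, and $f(r)\partial_x\lambda$ has zero integral on the circle. Thus $V=\gamma\,\Gamma_{\partial_x\lambda}+O(K_0)$.

By Step 1 and (2.5) with $\theta=N/2$, we have $\mu_u[V_u]\le N\mathcal D_u/2+C(H_u+K_0)$. Gronwall's lemma gives $H_s+N\int\mathcal D\le CK$. This proves the first two claims. The third follows from (2.5) with $\theta=N^{1-\kappa}$. $\square$

**Lemma 2.3.** *Let $\sigma$ be a smooth process with profile $r$, and let $a_s(z)$ be bounded and deterministic. W.o.p.,*
$$
\int_0^tS_a(\sigma_s)\,ds\le CK_0,\qquad\Big|\int_0^t\langle a_s,\hat\sigma_s\rangle\,ds\Big|\le C|\mathbb T|\,M/N.\tag{2.6}
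$$
*Let $k\ge K_0$, and start a process $\omega$ at time $s_1$ from a configuration $\omega_{s_1}\ge\sigma_{s_1}$ determined by the past. W.o.p., either its excess over $\sigma$ has more than $k$ particles, or*
$$
\Big|\int_{s_1}^{s_2}(\Gamma_a-\Lambda_a)(\omega_s)\,ds\Big|\le N^{-\kappa/2}k.\tag{2.7}
$$

**Proof:** Let $\mathcal E$ be the event that one of the claims fails, with a given sign of the integral. Suppose $P(\mathcal E)\ge e^{-K_0}$, and let $Q=P(\cdot\,|\,\mathcal E)$. Then $H(Q|P)\le K_0$.

The initial law $\mu$ of $\sigma$ satisfies $\log\mu[d\mu/d\nu_0]\le C|\mathbb T|(M/N)^2\le CK_0$. By the entropy inequality, the $Q$-law of the trajectory of $\sigma$ has entropy at most $CK_0$ relative to $P_0$. Lemma 2.2 then bounds the $Q$-mean of the first integral in (2.6) by $CK_0$. It bounds the mean of the second by $C(|\mathbb T|K_0)^{1/2}$, through the entropy inequality for a sum of independent variables. For a large constant in (2.6), this contradicts the definition of $\mathcal E$.

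For (2.7), write $\omega_{s_1}=\sigma_{s_1}+\zeta$. Under $Q$, $\zeta$ has at most $k$ particles, so its Shannon entropy is at most $Ck\log N$. The Shannon entropy of $\sigma_{s_1}$ is at most the sum of those of $\omega_{s_1}$ and $\zeta$. Also, $\log\nu_{s_1}$ differs by at most $Ck$ on the two configurations. Hence the $Q$-law of $\omega_{s_1}$ has entropy at most $Ck\log N$ relative to $\nu_{s_1}$.

Under $P$ the later clocks are independent of the past. By the chain rule, passing to the whole trajectory of $\omega$ adds at most $H(Q|P)$. Lemma 2.2 with $K=Ck\log N$ gives a contradiction for large $N$. $\square$

## §3. Barriers.

Positions along $e$ are now macroscopic. Let $K_1=N^\kappa K_0$. Write $\omega\preceq\sigma$ *on a set $D$ of points $(x,s)$* if w.o.p., at all times $s$, at most $CK_1$ sites of $\mathbb T$ with $(x,s)\in D$ belong to the excess of $\omega$ over $\sigma$. This relation is transitive.

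The symmetry $\omega(x,y)\mapsto1-\omega(-x,y)$ preserves the dynamics and reverses the order. So each statement below has a mirror image.

The first lemma says that second class particles travel at the speeds predicted by (1.1), with $O(K_1)$ exceptions.

**Lemma 3.1.** *Let $\sigma\le\sigma^*$ be smooth processes with profiles $r\le r^*$, and let $\omega$ be any process. Let $\theta>0$, and let $\xi_-(s)+2\theta<\xi_+(s)$ be smooth curves on $[s_1,s_2]$ bounding an arc. Suppose that*

1. *$\xi_-'\ge f'(r)$ within distance $\theta$ of $\xi_-$, and $\xi_+'\le f'(r)-\gamma(r^*-r)$ within distance $\theta$ of $\xi_+$;*
2. *$\omega\preceq\sigma$ on $[\xi_-,\xi_+]$ at time $s_1$;*
3. *$\omega\preceq\sigma^*$ within distance $\theta$ of $\xi_+$, during $[s_1,s_2]$.*

*Then $\omega\preceq\sigma$ on $[\xi_-+\theta,\xi_+-\theta]$ during $[s_1,s_2]$.*

**Proof:** Let $J=\lceil2/\kappa\rceil$ and $I_i(s)=[\xi_-+i\theta/J,\ \xi_+-i\theta/J]$. Suppose that w.o.p. the excess of $\omega$ over $\sigma$ in $I_i$ is at most $k\ge K_1$ at all times. We show that in $I_{i+1}$ it is at most $C(K_1+N^{-\kappa/2}k)$. Starting from $k=|\mathbb T|$, $J$ such steps prove the lemma.

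Let $\Psi(x,s)$ be smooth, equal to one on $I_{i+2/3}$ and zero outside $I_{i+1/3}$. Let it increase on the left and decrease on the right, each transition being translated along the corresponding curve. Write $a=\partial_x\Psi=a_+-a_-$.

Cut $[s_1,s_2]$ into a fixed number of intervals. Take them so short that, by finite speed, a second class particle moves less than $\theta/4J$ relative to the curves in each of them.

At the start of an interval, launch a process $\tilde\omega$ equal to $\omega\vee\sigma$ on $I_i$ and to $\sigma$ elsewhere. Then $\zeta=\tilde\omega-\sigma\ge0$ has at most $k$ particles. On the support of $\Psi$ it equals $(\omega-\sigma)_+$ initially, and dominates it throughout the interval. By hypothesis 3 and finite speed, the excess of $\tilde\omega$ over $\sigma^*$ within $3\ell$ sites of the support of $a_-$ stays below $CK_1$.

By (2.3), the drift of $\langle\Psi,\zeta\rangle$ is
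$$
\langle a_+(f'(r)-\xi_-'),\zeta\rangle+\langle a_-(\xi_+'-f'(r)),\zeta\rangle-\gamma\big(\Gamma_a(\tilde\omega)-\Gamma_a(\sigma)\big)+O(K_0).\tag{3.1}
$$
Its martingale has jumps $O(1/N)$ and bracket $O(|\mathbb T|/N)$, so it is at most $K_0$ w.o.p.

By (2.7), we may replace $\Gamma$ by $\Lambda$ in the time integral of (3.1), with error $CN^{-\kappa/2}k$. Now
$$
\Lambda_a(\tilde\omega)-\Lambda_a(\sigma)=\langle(a\zeta)^\leftarrow,\zeta^\to\rangle+\langle(a\zeta)^\leftarrow,\hat\sigma^\to\rangle+\langle(a\hat\sigma)^\leftarrow,\zeta^\to\rangle .
$$
The block averages of $\zeta$ and $a\zeta$ have squared $\ell^2$ norm at most $Ck$. So the last two terms are bounded by $CN^{-\kappa}k+N^\kappa S_a(\sigma)$. By (2.6), their time integral is $O(N^{-\kappa}k+K_1)$.

For the first term use $\zeta\ge0$ and
$$
\zeta\le(r^*-r)+(\sigma^*-r^*)-(\sigma-r)+(\tilde\omega-\sigma^*)_+ .
$$
These give
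$$
-\langle(a\zeta)^\leftarrow,\zeta^\to\rangle\le\langle(a_-\zeta)^\leftarrow,\zeta^\to\rangle\le\langle a_-(r^*-r),\zeta\rangle+Ck\ell/N+CK_1+\text{cross terms}.
$$
The cross terms involve the block averages of $\sigma-r$ and $\sigma^*-r^*$, and are bounded as before.

By hypothesis 1, the terms of (3.1) that remain have a nonpositive sum. Hence $\langle\Psi,(\omega-\sigma)_+\rangle$ grows by at most $C(K_1+N^{-\kappa/2}k)$ over each interval, and it starts below $CK_1$. Finite speed extends the bound from the endpoints of the intervals to all times, on $I_{i+1}$. $\square$

The next lemma converts an inequality for the entropy solution into an inequality between configurations.

**Lemma 3.2.** *Suppose the initial densities of $\omega$ stay in a compact subset of $(0,1)$ and converge, uniformly away from its jumps, to a piecewise smooth function $w(x)$ on the circle. Let $w(x,s)$ be the entropy solution. Let $D$ be a compact set of points with $0<s\le t$, and suppose $\sup w<u<1$ on a neighborhood of $D$. Then $\omega\preceq\sigma^u$ on $D$.*

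**Proof:** *Step 1: the barrier.* For small $\delta>0$ choose a step function $g(\cdot,0)$ with values in $\delta\mathbb Z\cap(0,1)$ that lies above the initial densities for large $N$. Take it within $C\delta$ of $w$ in $L^1$, with total variation at most $C$, and with all downward jumps of size $\delta$.

Write $(v|v')$ for a jump from $v$ on the left to $v'$ on the right. Move an upward jump $(v|v')$ at speed $\gamma(1-v-v')$, and a downward jump $(v+\delta|v)$ at speed $f'(v)$. When two jumps meet, erase the plateau between them. A generic small displacement of the initial jumps ensures that only two meet at any point.

Neighboring downward jumps move apart. An upward jump $(v|v')$ catches the downward jump $(v'|v'-\delta)$ only if $v<v'-2\delta$. So every collision leaves one upward jump or none, and there are finitely many collisions.

Upward jumps move as in the entropy solution. Each of the $O(1/\delta)$ downward jumps departs from it by $O(\delta^2)$ per unit time in $L^1$. By $L^1$ contraction,
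$$
\|g(\cdot,s)-w(\cdot,s)\|_1\le C\delta.\tag{3.2}
$$

Downward jumps are never created, keep their order and have constant speeds. Comparing the first and the last of them between $x$ and $x'>x$ gives
$$
g(x,s)\le g(x',s)+\delta+\frac{x'-x}{2\gamma s}.
$$
Average this over $x'\in[x,x+\sqrt\delta]$ and use (3.2). For small $\delta$, we find $g\le u$ on a neighborhood of $D$.

Say that $g$ is a *$\theta$-barrier* at time $s$ if, for every level $v$, $\omega\preceq\sigma^v$ at time $s$ on the set of points whose $\theta$-neighborhood has $g(\cdot,s)\le v$. We claim that $g$ is a $\theta$-barrier for every $\theta>0$, at every time without a collision. This holds at time zero. Together with finite speed, the claim proves the lemma.

*Step 2: between collisions.* Take a closed time interval without collisions, in which the jumps stay at least $d_0$ apart. Suppose $g$ is a $\theta$-barrier at its start, with $\theta$ small compared with $d_0$. Cut the interval into steps of length a small multiple of $d_0$.

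During a step, finite speed preserves the bound on the middle part of each plateau. Near each jump it preserves the bound by the higher of the two levels.

For an upward jump $(v|v')$, apply Lemma 3.1 with $\sigma=\sigma^v$ and $\sigma^*=\sigma^{v'}$ to an arc in the lower plateau. Its right end follows the jump at distance $\theta$, and its left end moves at speed $\gamma$. Hypothesis 1 holds because $\gamma(1-v-v')=f'(v)-\gamma(v'-v)$.

For a downward jump $(v+\delta|v)$, take $\sigma=\sigma^*=\sigma^v$ and again an arc in the lower plateau. Its left end follows the jump at distance $\theta$, and its right end moves at speed $-\gamma$.

Each step increases $\theta$ by as little as we wish. So $g$ is a $2\theta$-barrier throughout the interval.

*Step 3: a collision at time $s_c$.* By induction and Step 2, $g$ is a $\theta$-barrier at time $s_c-\tau$ for all $\theta>0$ and all small $\tau>0$. By finite speed it is a $C\tau$-barrier at time $s_c+\tau$, with one possible exception. The erased plateau may be higher than both of its neighbors, with levels $v$, $v'$, $v'-\delta$.

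In that case $\omega\preceq\sigma^{v'}$ on a fixed neighborhood of the collision, by finite speed. Prolong the two jumps as straight lines up to time $s_c+\tau$, and apply Lemma 3.1 to each as in Step 2. We get $\omega\preceq\sigma^v$ to the left of the first line and $\omega\preceq\sigma^{v'-\delta}$ to the right of the second, with arbitrarily small margins.

At time $s_c+\tau$ the lines have crossed, so the two regions cover the neighborhood. Since $v<v'-\delta$, we have $\omega\preceq\sigma^{v'-\delta}$ there. Thus $g$ is a $C\tau$-barrier in this case too.

Just after the collision, the distances between the jumps are bounded below independently of $\tau$. So Step 2 applies from time $s_c+\tau$, and $\tau$ is arbitrary. This proves the claim. $\square$

**Proof of Theorem 2.1.** By localization we work on $\mathbb T$. Passing to subsequences, we may assume $y_N\to y_*$. This also gives the uniformity, since the bounds proved below are smaller than (2.1) and (2.2) by a factor $CN^{-\kappa}$. By compactness we may assume that $a$ is supported in a thin tube around one regular characteristic of the row $y_*$. Call its starting point $x_0$.

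Since $2\gamma t\,\partial_x\rho_0(x_0,y_*)<1$, we can choose a smooth periodic function $r(\cdot,0)$ that equals $\rho_0(\cdot,y_N)$ near $x_0$ and satisfies $2\gamma t\max\partial_xr(\cdot,0)<1$, uniformly in $N$. The solution $r$ of (1.1) is smooth up to time $t$. For some small $h>0$, it equals $\rho(\cdot,y_N,\cdot)$ on the tube of characteristics issued from $[x_0-h,x_0+h]$.

Let $\sigma$ have initial densities $\rho_0(z/N)$ on that interval and $r(\cdot,0)$ elsewhere. It is a smooth process with profile $r$. Let $\sigma^\pm$ have the same initial densities shifted by $\pm\delta$. Their profiles are
$$
r^\pm(x,s)=r(x\pm2\gamma\delta s,s)\pm\delta .
$$
We have $1+2\gamma s\,\partial_xr\ge c>0$, so $c\delta\le\pm(r^\pm-r)\le C\delta$.

We claim that $\sigma^-\preceq\eta\preceq\sigma^+$ on a slightly thinner tube. For small times this follows from finite speed, since $\eta_0=\sigma_0$ near $x_0$. Cover the rest of the tube by finitely many rectangles, on each of which $r<u<r^+$ for some constant $u$. Lemma 3.2 gives $\eta\preceq\sigma^u$ there, and its mirror image gives $\sigma^u\preceq\sigma^+$. The lower bound is obtained in the same way.

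Let $\xi_\pm$ start at $x_0\pm h/2$ and solve $\xi_\pm'=f'(r(\xi_\pm,s))\mp C'\delta$. For a large constant $C'$, hypothesis 1 of Lemma 3.1 holds with $\theta=\delta$ and $r^*=r^+$. So does its mirror image, with $r^-$. By Gronwall's lemma the two curves stay within $O(\delta)$ of characteristics.

Taking $\delta$ small, we conclude that $\eta\preceq\sigma$ and $\sigma\preceq\eta$ on the tube issued from $[x_0-h/4,x_0+h/4]$. We may therefore replace $\eta$ by $\sigma$ in (2.1) and (2.2), at a cost $CK_1$.

By Lemma 2.3, $|\int\Gamma_a(\sigma_s)\,ds|\le CK_0$, and the linear integral is at most $C|\mathbb T|M/N$. Finally, $\rho-r=O(M/N)$ on the support of $a$. By (2.6), changing the centering from $r$ to $\rho$ costs $C|\mathbb T|(M/N)^2\le CK_0$ in (2.1) and $C|\mathbb T|M/N$ in (2.2). $\square$

## §4. Proof of Theorems 1.1, 1.2 and 1.3.

Let $G_s$ be a test function whose derivative $\partial_xG_s$ is supported on the characteristics ending in a compact subset of $R_t$. Let $\Delta$ be the discrete transversal Laplacian. Dynkin's formula and (2.3), with $\rho$ in place of $r$, give
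$$
\begin{aligned}
\langle G_t,\eta_t\rangle-\langle G_0,\eta_0\rangle=\mathcal M_t+\int_0^t\Big\{&\langle\partial_sG+N\Delta G,\eta_s\rangle+\langle\partial_xG,\,f(\rho)+f'(\rho)(\eta_s-\rho)\rangle\\
&-\gamma\sum_z\partial_xG\,(\eta_s-\rho)(z)\,(\eta_s-\rho)(z+e)+\text{error}\Big\}\,ds .
\end{aligned}\tag{4.1}
$$
Here $\mathcal M$ is a martingale. The error is a sum of terms of size $O(1/N)$ per site, each depending on the configuration in one row.

**Proof of Theorems 1.1 and 1.3.** Take $G_s=\varphi_s$. Then $N\Delta G=O(1/N)$, and the terms linear in $\eta-\rho$ cancel by (1.2). Group the rows into $O(N^{(d-1)/2})$ blocks of side $\lceil\sqrt N\rceil$. Formula (4.1) becomes
$$
\langle\varphi,\eta_t\rangle-\langle\varphi_0,\eta_0\rangle=\mathcal M_t+B_N+\sum_i\mathcal R_i,\qquad B_N=\int_0^t\sum_z\big(\rho\,\partial_s\varphi_s+f(\rho)\,\partial_x\varphi_s\big)\,ds.\tag{4.2}
$$
The remainder $\mathcal R_i$ depends only on the trajectory in the $i$-th block, and is bounded by a power of $N$. By (2.1), w.o.p.
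$$
|\mathcal R_i|\le CN^{2\kappa}K_0\le CN^{4\kappa}M^{d-1}.
$$
The martingale has jumps $O(1/N)$ and bracket $O(N^{d-1})$.

For Theorem 1.3, note that $\rho$ is a weak solution of (1.1). Comparing sums with integrals,
$$
\langle\varphi_0,\rho_0\rangle+B_N=N^d\int\varphi\,\rho(\cdot,t)+O(N^{d-1}).
$$
W.o.p., both $\mathcal M_t$ and $\langle\varphi_0,\eta_0-\rho_0\rangle$ are at most $N^{d/2+\kappa}$, and $d/2\le d-1$. Also $\sum_i|\mathcal R_i|\le CN^{d-1+(d+3)\kappa}$ w.o.p. Since $\kappa$ is arbitrarily small, Theorem 1.3 follows.

Now let $d=2$, so that $E\mathcal R_i^2\le CN^{1+10\kappa}$. By localization, the remainders of two blocks at distance more than $2M$ coincide w.o.p. with independent variables. Their covariance is therefore smaller than any power of $N$. Each of the $O(\sqrt N)$ blocks has $O(N^\kappa)$ blocks within that distance. Hence
$$
\operatorname{Var}\sum_i\mathcal R_i\le CN^{3/2+11\kappa}.
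$$
Center (4.2) and divide by $N$. This gives
$$
E\big(Y^N_t(\varphi)-Y^N_0(\varphi_0)\big)^2\le CN^{-1}+CN^{-1/2+11\kappa}.
$$
The joint Gaussian limit follows from the central limit theorem for the independent variables $\eta_0(z)$. $\square$

**Proof of Theorem 1.2.** Take $y_N=y_0$ and
$$
G_s(x,y)=\varphi_s(x/N)\,\psi_{t-s}\big((y-Ny_0)/\sqrt N\big).
$$
The rows with $|y-Ny_0|>M/8$ contribute less than any power of $N$, by the Gaussian tails of $\psi_\lambda$. The time derivative of $\psi_{t-s}$ cancels $N\Delta G$, up to $O(1/N)$ per site.

By (1.2) in the row $y_0$, the coefficient of $\eta-\rho$ in (4.1) is $O(M/N)$. By Theorem 2.1, the linear term, the quadratic term and the errors are together $O(N^{1/2+5\kappa})=o(N^{3/4})$ w.o.p. Therefore
$$
\langle G_t,\eta_t\rangle=\langle G_0,\eta_0-\rho_0\rangle+\mathcal M_t+B'_N+o(N^{3/4}),\tag{4.3}
$$
where
$$
B'_N=\langle G_0,\rho_0\rangle+\int_0^t\sum_z\psi_{t-s}\,\big(\rho\,\partial_s\varphi_s+f(\rho)\,\partial_x\varphi_s\big)\,ds .
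$$

We first identify $B'_N$. Put $m_s(y)=\int\varphi_s(x)\rho(x,y,s)\,dx$. By (1.1),
$$
\partial_sm_s=\int\big(\rho\,\partial_s\varphi_s+f(\rho)\,\partial_x\varphi_s\big)\,dx .
$$
This integrand is supported where $\rho$ is smooth, and $m_0$ is smooth. So $m_s(y)$ is smooth near $y_0$. Replace the sums in $x$ by integrals, with error $O(1)$ per row, and those in $y$ by Poisson summation. Up to $O(\sqrt N)$,
$$
B_N'=N^{3/2}\int\Big[\psi_t(u)\,m_0\big(y_0+\tfrac u{\sqrt N}\big)+\int_0^t\psi_{t-s}(u)\,\partial_sm_s\big(y_0+\tfrac u{\sqrt N}\big)\,ds\Big]du .
$$
Expand $m$ to first order in $u/\sqrt N$. Since $\int\psi_\lambda\,du$ and $\int u\,\psi_\lambda\,du$ do not depend on $\lambda$, we obtain $B'_N=\langle G_t,\rho(\cdot,t)\rangle+O(\sqrt N)$. This is the centering in the theorem.

The variance of the first term of (4.3), divided by $N^{3/2}$, tends to the first term of (1.3). The jumps along $e$ contribute $O(\sqrt N)$ to the bracket of $\mathcal M$. The transversal jumps contribute
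$$
\int_0^t\sum_{x,y}\varphi_s^2\,(\psi'_{t-s})^2\,\big(\eta_s(x,y+1)-\eta_s(x,y)\big)^2\,ds+o(N^{3/2}).
$$

The entropy solution $\rho(\cdot,y_0,\cdot)$ is continuous at almost every $(x,s)$; see Dafermos (2016), Chapter 11. Let $u$ be its value at such a point. For each $\delta>0$, Lemma 3.2 and its mirror image give $\sigma^{u-\delta}\preceq\eta\preceq\sigma^{u+\delta}$ on a neighborhood of the point. There we may replace $\eta$ by $\sigma^u$, with an error $O(\delta)+o(1)$ in the average. The law of large numbers for $\sigma^u$ then replaces the squared difference by $2\chi(u)$. So the bracket, divided by $N^{3/2}$, converges in probability to the second term of (1.3).

Reveal the variables $\eta_0(z)$ one at a time before starting the clocks. The first two terms of (4.3) then form a single martingale with bounded jumps. The martingale central limit theorem completes the proof. $\square$

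**Remark 4.1.** We have not proved Theorem 1.1 for test functions that vary along $e$ across a shock, or inside a rarefaction fan issued from an initial discontinuity. The displacement of a shock in Theorem 1.2 is defined through the mass around it. We do not claim that the front is sharp on the scale $N^{1/4}$.

**Remark 4.2.** In dimension $d$ the argument bounds the variance of the remainder in (4.2) by $N^{3(d-1)/2+\varepsilon}$, while the central limit theorem needs $o(N^d)$. For $d=3$ it misses by a factor $N^\varepsilon$. The symmetry of the transversal jumps is used in the localization property, so an oblique drift is not covered.
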